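\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\Large\textbf{Intersecting loops, critical stuffed maps, and universality of the dilute $O(n)$ point}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}\textbf{Abstract}\end{center}

\noindent\textsf{We prove that the dilute critical point of the $O(n)$ model on random planar maps survives when the loops are allowed to cross. The result holds for every $n=2\cos\pi b\in(0,2)$ and every small non-negative perturbation by faces carrying arbitrary systems of strands. No exact solution of these models is known. We construct a critical point at which the perimeter exponent is $2+b$ and the string susceptibility exponent is $-b$. The rescaled volume converges to the area of the Liouville quantum disc, the gasket converges to the stable carpet, and the nesting depth grows at the same rate as without crossings. The proof regards clusters of intersecting loops as the cells of a stuffed map. It rests on a skeleton expansion which converges at the critical point, and on an identity which prevents the renormalization of $n$.}

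\section{Introduction}

\subsection{Problem and main results}

Consider the formal integral over $N\times N$ hermitian matrices $X,\Phi_1,\dots,\Phi_n$ with weight
\begin{equation}\label{mm}
\exp\Big\{-\frac Nu\,\Tr\Big(\frac{X^2}{2}-\frac{gX^4}{4}+\sum_i\frac{\Phi_i^2}{2}-\frac h2\sum_iX\Phi_iX\Phi_i-\frac w4\sum_{i,j}\Phi_i\Phi_j\Phi_i\Phi_j\Big)\Big\}.
\end{equation}
Its planar limit enumerates quadrangulations carrying loops, with a weight $n$ per loop and $w$ per crossing. It makes sense for real $n$, and we fix
\[
n=2\cos\pi b,\qquad 0<b<1/2 .
\]
For $w=0$ the $\Phi_i$ are Gaussian, and one recovers the rigid loop model solved in \cite{BBG}. That model has a dilute critical point $(g^*,h^*)$, whose exponents depend continuously on $n$.

For $w>0$ the integration over the $\Phi_i$ produces interactions of all orders between the eigenvalues of $X$. Borot \cite{B14} introduced stuffed maps to describe such multi-trace models, with intersecting loops as one of his examples. Away from criticality, he reduced all topologies to the disc and the cylinder. The disc obeys a non-linear, non-local equation which cannot be solved in general. The purpose of this article is to analyze that equation at a critical point where the matter is itself critical.

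We allow a general \emph{perturbation of size $\eps$}, defined in \S\ref{Sdef}. It may contain faces of any even degree, crossed by any number of strands in any pattern, and multi-trace terms in $X$. The model \eqref{mm} with $0\le w\le\eps^4$ is the basic example. Let $W_k(u)$ be the generating series of discs of perimeter $2k$, and $F(u)=\sum_VF_Vu^V$ that of spheres, where $V$ is the number of vertices. We write $\mathbb E_k$ for the expectation over discs of perimeter $2k$ at $u=1$, and $\mathbb E^\bullet_k$ for the expectation over such discs with a marked vertex.

\begin{theorem}\label{main}
For each $n\in(0,2)$ there is $\eps_0>0$ with the following property. For every perturbation of size $\eps\le\eps_0$, there is a point $(g,h)=(g^*,h^*)+O(\eps)$ at which $W_k(1)$ and $F(1)$ are finite and the following statements hold, with positive constants $\gamma,C_1,C_2,C_3$.
\begin{itemize}
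\item[(i)] \emph{Perimeter.} $W_k(1)\sim C_1\,\gamma^{2k}\,k^{-2-b}$ as $k\to\infty$.
\item[(ii)] \emph{String susceptibility.} $\sum_{V>L}V^2F_V\sim C_2\,L^{-b}$ as $L\to\infty$.
\item[(iii)] \emph{Volume.} $\mathbb E_k[V]\sim C_3k^2$, and $V/\mathbb E_k[V]$ converges in law to $b/\xi$, where $\xi$ is a Gamma variable of shape $1+b$.
\item[(iv)] \emph{Gasket.} Condition the gasket of a disc of perimeter $2$ to have $L$ vertices, and divide its graph distance by $L^{1/(3+2b)}$. It converges in law, for the Gromov--Hausdorff--Prokhorov topology, to a multiple of the stable carpet of index $\frac32+b$.
\item[(v)] \emph{Nesting.} Let $D$ be the number of cells (see \S\ref{Ssub}) separating the marked vertex from the boundary. For $z$ close to $1$, $\mathbb E^\bullet_k[z^D]\asymp k^{b-b(z)}$, where $2\cos\pi b(z)=zn$. In particular $D/\ln k\to n/(\pi\sqrt{4-n^2})$ in probability.
\end{itemize}
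\end{theorem}

Statement (ii) is the summed form of $F_V\approx V^{\gamma_{\rm str}-3}$ with $\gamma_{\rm str}=-b$. This is the value predicted by the KPZ relation for central charge $1-6b^2/(1+b)$. The law in (iii) is, up to scale, that of the area of the unit-boundary quantum disc of parameter $2/\sqrt{1+b}$ (see \cite{ADH}).

\subsection{Motivations and earlier work}

The exponents of the two-dimensional $O(n)$ model were derived by Nienhuis \cite{Nie} for loops which cannot cross. Their relevance to generic $O(n)$-symmetric systems rests on the hypothesis that crossings do not change the critical point. Jacobsen, Read and Saleur \cite{JRS} argued that this is true at the dilute point and false in the dense phase. Numerical support is given in \cite{JS}. Theorem~\ref{main} proves the first of these two predictions on the random lattice, for small crossing weights. The matrix models concerned also arise in the enumeration of alternating links, where they are described as unsolved \cite{ZJ}.

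Without crossings, the model on a random lattice goes back to Kostov \cite{Kos}. The gasket decomposition is due to Borot, Bouttier and Guitter \cite{BBG}, and the phase diagram of the rigid model was justified by Budd and Chen \cite{Bud}. For that model, (iii) is a theorem of A\"{\i}d\'ekon, Da Silva and Hu \cite{ADH}, and the nesting was studied in \cite{BBD,Bud}. Duplantier and Guitter \cite{DG} recently added cylindrical cells, through an exact reduction to the rigid model. Conformal scaling limits of Fortuin--Kasteleyn maps are announced in \cite{OAI}. None of these works allows crossings. On regular lattices, stability under non-integrable perturbations is known for free-fermion points such as the Ising model \cite{GGM}. We know of no earlier result of this kind for general $n$.

Our method borrows several ideas. The variational formula of \S\ref{Svar} is the functional of Luttinger and Ward \cite{LW}. Convergent sums of planar skeleton graphs go back to 't~Hooft and Rivasseau \cite{tH,Riv}. The ordering of scales in Lemma~\ref{power} is that of Hepp sectors. Our hypothesis \eqref{H} plays the role of the bubble condition in the lace expansion \cite{BS}.

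\subsection{Outline}

Section~\ref{S2} defines the model and reduces it to usual maps. Section~\ref{S3} expands clusters of loops over simple bipartite maps. Section~\ref{S4} shows that this expansion converges at criticality, and that it changes the equation of the rigid model only by a less singular term. Section~\ref{S5} studies the linear operator of the rigid model. We construct the critical point in Section~\ref{S6} and derive the exponents in Section~\ref{S7}.

\section{The model}\label{S2}

\subsection{Definition and notations}\label{Sdef}

A \emph{tile} is an oriented polygon of even degree with a perfect matching on a non-empty set of its sides, considered up to rotation. These sides are called \emph{visited}. Matched sides are joined by an arc, and arcs may cross. The \emph{rigid} tile is the quadrangle with two opposite sides visited. An \emph{empty cell} is a sphere with $j\ge1$ polygonal boundaries of even lengths $\ell_1,\dots,\ell_j\ge2$, as in \cite{B14}.

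A \emph{configuration} is a sphere obtained by gluing tiles and empty cells along their sides, visited sides being glued to visited sides. The arcs then form loops. The weights are:
\begin{itemize}
\item $u$ per vertex and $n$ per loop;
\item $g$ per empty quadrangle and $h$ per rigid tile;
\item $w_\tau\ge0$ for any other tile $\tau$, and $w_{\ell_1,\dots,\ell_j}\ge0$ for any other empty cell.
\end{itemize}
Unrooted objects are weighted by the inverse of their number of automorphisms. A \emph{disc} has one additional rooted face, with no visited side and no weight. We set $W_0=u$.

The perturbation $(w)$ has \emph{size $\eps$} if $w_{\ell_1,\dots,\ell_j}\le\eps^{\ell_1+\dots+\ell_j}$ and if, for each $k$, the weights of the non-rigid tiles which can be drawn on a fixed $2k$-gon add up to at most $\eps^{2k}$. Any finite list of tiles and cells with small enough weights satisfies this condition.

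We fix exponents
\begin{equation}\label{expo}
\tfrac23b<\beta<\beta'<b<\alpha<\min(2\beta,\tfrac12).
\end{equation}
The letter $C$ denotes constants independent of $\eps$, and $\eps$ is always taken small enough. A series is \emph{positive} if its coefficients are non-negative. We set $\theta=x\partial_x$ and
\[
E_r[f]=\frac1\pi\int_0^\pi f(2\sqrt r\cos\phi)\,\dd\phi,\qquad\text{so that}\quad E_r[x^{2k}]=\binom{2k}{k}r^k,\quad r\partial_rE_r[f]=\tfrac12E_r[\theta f].
\]

\subsection{Substitution}\label{Ssub}

A \emph{cluster} is a maximal set of tiles connected through visited edges, glued along these edges only. It is a sphere with holes. The length of a hole is the number of unvisited sides around it. A vertex with no unvisited edge counts as a hole of length $0$. A \emph{cell} is a cluster or an empty cell. Thus a configuration is a stuffed map.

Let $\rho$ be the linear form on polynomials with $\rho(x^{2k})=W_k$ and $\rho(x^{2k+1})=0$. The generating series of cells is
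\[
\mathcal C[\rho]=\sum_{\text{cells}}\frac{\text{weight}}{|\mathrm{Aut}|}\prod_{\text{holes}}\rho(x^{\text{length}})=\frac g4\,\rho(x^4)+\mathcal C_0[\rho]+\mathcal C_1[\rho],
\]
where $\mathcal C_1$ collects the clusters. Define the \emph{potential} $Q$ by $\mathrm D\mathcal C[\nu]=\nu(Q)$ for all linear forms $\nu$, where $\mathrm D$ is the differential in $\rho$. The total length of the holes of a cell is even, so $Q$ is even:
\[
Q(x)=\frac{gx^4}{4}+U_0(x)+U(x)=Q(0)+\sum_{k\ge1}q_k\frac{x^{2k}}{2k}.
\]
Here $U_0$ and $U$ come from $\mathcal C_0$ and $\mathcal C_1$.

The \emph{gasket} of a disc is the connected component of unvisited edges containing the boundary. Each of its inner faces is a hole of a cell, whose other holes are filled with arbitrary discs. Therefore, as in \cite{BBG,B14}, $W_k$ enumerates usual bipartite maps with weight $q_j$ per face of degree $2j$. We recall the solution of the latter problem \cite{BDG,BBG}. Set
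\begin{equation}\label{v}
v(r)=r-\tfrac12E_r[\theta Q]=r-\tfrac12\sum_{k\ge1}q_k\binom{2k}{k}r^k .
\end{equation}
If $v(r)=u$ has a positive root, and $R_u$ is the smallest one, then pointed usual maps are counted by $\binom{2k}{k}R_u^k$, and
\begin{equation}\label{sub}
\boxed{\;\rho(f)=\int_0^{R_u}E_r[f]\,v'(r)\,\dd r .\;}
\end{equation}
Iterating $\rho\mapsto Q\mapsto\rho$ from $\rho=u\delta_0$ counts discs of bounded nesting depth. Hence $(W_k)$ is the \emph{smallest} non-negative solution of \eqref{v}--\eqref{sub}.

For a function $\psi$ with bounded support in $[0,\infty)$, let
\begin{equation}\label{nu}
\nu_\psi(f)=\psi(0)f(0)+\int\psi(r)\,\partial_rE_r[f]\,\dd r,\qquad \mathcal T_u\psi(r)=\tfrac12E_r\big[\theta\,\mathrm DQ[\nu_\psi]\big]\quad(r<R_u).
\end{equation}
We put $\mathcal T_u\psi=0$ for $r\ge R_u$. The operator $\mathcal T_u$ preserves non-negativity. An integration by parts gives $\rho=\nu_{J_u}$ with $J_u=(u-v)\mathbf 1_{[0,R_u)}$. A marked vertex lies either in the gasket or behind one of its faces. Consequently
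\begin{equation}\label{psi}
\partial_u\rho=\nu_{\psi_u},\qquad \psi_u=\partial_uJ_u=1+\mathcal T_u\psi_u=\sum_{j\ge0}\mathcal T_u^{\,j}1\quad\text{on }[0,R_u).
\end{equation}
The $j$-th term counts the pointed discs with $D=j$. On its domain, $\psi_u(r)$ increases with $r$ and with $u$.

\section{Skeleton expansion}\label{S3}

In this section $\rho$ is arbitrary, and the identities are between formal series in $h$ and $(w)$.

\subsection{Strips}

Collapse each hole of a cluster to a point. This gives a planar map whose faces are the tiles and whose edges are the visited edges. Its faces have even degree, so it is bipartite. A vertex $i$ coming from a hole of length $\ell_i$ carries the monomial $x_i^{\ell_i}$.

A \emph{strip} is such a map cut open along a marked oriented edge $aa'$. The open strand receives no weight $n$. We also allow the trivial strip, a single edge of weight $1$. Let $G(x,x')$ be the generating series of strips, with $x_a=x$, $x_{a'}=x'$, and $\rho$ applied to all other variables. It is symmetric, and its terms have even total degree.

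A \emph{skeleton} $S$ is a simple bipartite planar map with at least two edges. Its faces have degree at least $4$. Put a tile in each face, so that the visited sides are the edges of the face and the unvisited sides are inserted in the corners. Let $A_S((x_i))$ be the sum over all such choices of $n^{\#\text{loops}-1}\prod w_\tau\prod x_i^{\ell_i}$. Let $B(x,x')$ be the generating series of non-rigid tiles with exactly two visited sides. For an edge $e=ij$ we write $G_e=G(x_i,x_j)$.

\begin{lemma}\label{strip}
We have
\begin{equation}\label{Xi}
G=\frac1{1-hxx'-\Sigma},\qquad\Sigma=B+\Xi,\qquad \Xi=\sum_{S\text{ rooted at }aa'}\ \Big(\bigotimes_{i\ne a,a'}\rho\Big)\Big(A_S\prod_{e\neq aa'}G_e\Big).
\end{equation}
\end{lemma}

\pf Cut a strip along all edges joining $a$ to $a'$. This gives a sequence of strips with no inner edge $aa'$. If such a piece has no inner edge at all, it is a tile with two visited sides.

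Otherwise, for each pair of adjacent vertices other than $\{a,a'\}$, the edges between them span a strip. Two of these strips are nested or have disjoint interiors. Replace the maximal ones by single edges, and identify the two outer edges. The result is a rooted skeleton, and the construction is reversible. Each strip carries exactly one open strand, so the loop weights multiply. \epf

\subsection{Variational formula}\label{Svar}

Set $D_0=1-hxx'-B$, so that $1/G-D_0=-\Xi$.

\begin{lemma}\label{LWl}
Consider the functional of $\rho$ and of a symmetric series $G$:
\[
\mathcal A[\rho,G]=\frac n2\,\rho^{\otimes2}\big(\ln G-D_0G+1\big)+\sum_S\frac{n}{|\mathrm{Aut}\,S|}\Big(\bigotimes_i\rho\Big)\Big(A_S\prod_eG_e\Big).
\]
At the series $G$ of Lemma~\ref{strip}, it is stationary in $G$ and equal to $\mathcal C_1[\rho]$.
\end{lemma}

\pf Each edge has two orientations. So the derivative in a direction $\dot G$ is $\frac n2\rho^{\otimes2}\big((1/G-D_0+\Xi)\dot G\big)=0$.

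Now give an extra weight $\lambda$ to each visited edge. By the definition of strips, $\lambda\partial_\lambda\mathcal C_1=\frac n2\rho^{\otimes2}(G-1)$. By stationarity, $\lambda\partial_\lambda\mathcal A=\frac n2\rho^{\otimes 2}\big((1-D_0+\Xi)G\big)=\frac n2\rho^{\otimes2}(G-1)$. Both $\mathcal C_1$ and $\mathcal A$ vanish at $\lambda=0$. \epf

\subsection{Derivatives of the potential}

By stationarity, $U(x)=\mathcal A_1(x,G(x,\cdot))$, where
\begin{equation}\label{U}
\mathcal A_1(x,f)=n\rho\big(\ln f-D_0(x,\cdot)f+1\big)+\sum_{(S,a)}\frac{n}{|\mathrm{Aut}(S,a)|}\Big(\bigotimes_{i\ne a}\rho\Big)\Big(A_S\prod_{i\sim a}f(x_i)\prod_{e\not\ni a}G_e\Big)\Big|_{x_a=x}.
\end{equation}
The sum runs over skeletons with a marked vertex. At $f=G(x,\cdot)$ the first term equals $n\rho(\ln G-\Xi G)$. The computation of Lemma~\ref{LWl} shows that $\mathcal A_1$ is stationary in $f$ at this point, for each $x$.

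Given a linear form $\nu$, we write a dot for $\mathrm D[\nu]$. In particular $\dot G=G^2\dot\Sigma$.

\begin{lemma}\label{der}
We have
\begin{align}
U'''(x)&=n\rho\big(2(\partial_x\ln G)^3+G\,\partial_x^3B+3\,\partial_xG\,\partial_x^2B\big)+Y_1(x),\label{d1}\\
\dot U(x)&=n\nu\big(\ln G(x,\cdot)\big)+Y_2(x),\label{d2}\\
\mathrm D^3\mathcal C_1[\nu,\nu,\nu]&=n\rho^{\otimes2}\big((G\dot\Sigma)^3\big)-3n\,(\nu\otimes\rho)\big((G\dot\Sigma)^2\big)+Y_3 .\label{d3}
\end{align}
The $Y$'s are the following sums over skeletons.
\begin{itemize}
\item In $Y_1$, three $x$-derivatives act on the sum in \eqref{U}. Each acts on $A_S$ or on an edge at $a$, and no edge is differentiated twice.
\item In $Y_2$, one replacement is made in the sum in \eqref{U}. It is either $\rho\to\nu$ at a vertex not adjacent to $a$, or $G\to\dot G$ on an edge not containing $a$.
\item In $Y_3$, three such replacements are made at distinct places in the sum defining $\mathcal A$. The case of an edge together with its two endpoints is excluded.
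\end{itemize}
\end{lemma}

\pf Suppose that $\partial_f\mathcal B=0$ along a curve $\zeta(x)=(x,f(x))$. Then $\mathcal B(\zeta)''=\mathcal B''(\zeta',\zeta')$. Differentiating the stationarity condition gives $\mathcal B''(\zeta',\zeta'')=0$. Hence $\mathcal B(\zeta)'''=\mathcal B'''(\zeta',\zeta',\zeta')$: the third derivative may be computed along the tangent line. For $\mathcal B=\mathcal A_1$ this is \eqref{d1}.

For \eqref{d2}, we may differentiate \eqref{U} at fixed $f$. The first term gives $n\nu(\ln G-\Xi G)$. Since $S$ is simple, a vertex adjacent to $a$ determines a root edge. So the replacements $\rho\to\nu$ next to $a$ add up to $n\nu(\Xi G)$, which cancels the second piece.

For \eqref{d3}, differentiate $\mathcal A$ three times along the line of direction $(\nu,\dot G)$. Its first term gives the two displayed terms and $-3n\nu^{\otimes2}(\Xi\dot G)$. The latter cancels the excluded case. \epf

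The formula \eqref{d1} is the reason why $n$ is not renormalized. Its main term involves only $\partial_x\ln G$, and so does not see the residue of $G$ at its pole.

When $\rho$ and $\nu$ have non-negative moments, the series $G$, $\ln G$, $\Xi$, $\dot\Sigma$ and $Y_i$ are positive. After moving the negative terms to the other side, all the above identities involve only positive series. They therefore hold for numerical weights whenever the sums are finite. We often use that a positive series and its derivatives are bounded in modulus by their values at $(|x_i|)$.

\section{Convergence at criticality}\label{S4}

In this section $\rho$ is an even probability measure on $(-\gamma,\gamma)$. We write $s=1-x^2/\gamma^2$, and similarly $s'$, $s_i$. We assume
\begin{equation}\label{H}
M^{-1}\le\gamma\le M,\qquad\int s^{-2-\beta}\,\dd\rho\le M .
\end{equation}
Constants may depend on $M$. We expect a density of order $s^{1+b}$ at the dilute point, in which case \eqref{H} holds because $\beta<b$.

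\subsection{Power counting}

Let $S$ be a skeleton, possibly with its root edge $aa'$ deleted. Put \emph{charges} $d_i,d_e\ge0$ on its vertices and edges. For a set $I$ of vertices, let $d(I)$ be the total charge of these vertices and of the edges between them.

\begin{lemma}\label{power}
Let $\eta\ge0$. Assume that
\[
d(I)\le\eta+\begin{cases}2+\beta&\text{if }|I|=1,\\ 3+2\beta&\text{if }|I|=2,\\ 4+3\beta&\text{if }|I|\ge3.\end{cases}
\]
If the root edge is deleted and $I\supseteq\{a,a'\}$, the right-hand side may be increased by $1$. Then, for all $s_i\in(0,1]$,
\[
\prod_{e=ij}(s_i+s_j)^{-1-d_e}\le\big(\min_is_i\big)^{-\eta}\prod_is_i^{-2-\beta+d_i}.
\]
\end{lemma}

\pf A simple bipartite planar graph on $p\ge3$ vertices has at most $2p-4$ edges. So the number $e(I)$ of edges inside $I$ satisfies $e(I)+d(I)\le(2+\beta)|I|+\eta$ for every $I$.

Number the vertices so that $s_1\le s_2\le\cdots$, and bound each $s_i+s_j$ from below by its larger term. The product is then at most $\prod_i s_i^{-\mu_i}$, where $\mu_1+\dots+\mu_j$ is the total exponent of the edges inside $\{1,\dots,j\}$. Thus $\sum_{i\le j}(\mu_i-2-\beta+d_i)\le\eta$ for all $j$. The sequence $\ln(1/s_i)$ is non-negative and non-increasing, so Abel summation concludes. \epf

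We use the lemma with $\eta=0$ unless stated otherwise, according to the following rules.
\begin{itemize}
\item Each edge carries $|G|\le C/(s+s')$. An additional factor $1/(s+s')$, such as the one produced by a derivative, is a charge $1$ on that edge.
\item A vertex of charge $0$ can be integrated against $\rho$. A vertex of charge $d$ can be integrated against any measure for which $s^{-2-\beta+d}$ is integrable, for instance $s^{-d}\rho$.
\item A vertex which is not integrated and has charge $2+\beta-d$ leaves a factor $s^{-d}$.
\end{itemize}
For $|x_i|\le2\gamma$, the tiles filling a face of degree $2j$ have total weight at most $2\eps^{2j}$. So $|A_S|\le(4\eps^2)^E$ if $S$ has $E$ edges. By Cauchy's estimates, the derivatives of $A_S$ of order at most $3$ obey the same bound for $|x_i|\le\gamma$, up to a constant. There are at most $12^E$ rooted planar maps with $E$ edges, and polynomially many ways to place a bounded number of charges. Hence, \emph{whenever the charges satisfy the hypothesis of Lemma~\ref{power}, the sum over all skeletons is $O(\eps)$ times the factors left by the lemma}.

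Similarly, $B$ and $U_0$ are holomorphic and $O(\eps)$ when their arguments have modulus at most $2\gamma$.

\subsection{The critical strip}

Let $G_*(x,x')=(1-xx'/\gamma^2)^{-1}$.

\begin{proposition}\label{PG}
There is $h=\gamma^{-2}+O(\eps)$ for which $G$ converges in $|x|,|x'|<\gamma$, the series $\Sigma$ is $O(\eps)$ there, and for real $x,x'$,
\begin{gather}
|G|\le\frac{C}{s+s'},\qquad|\partial_xG|\le\frac C{(s+s')^2},\label{G1}\\
\big|\partial_x\ln(G/G_*)\big|\le C\eps(s+s')^{\beta-1},\qquad\big|\partial_x\partial_{x'}\ln(G/G_*)\big|\le C\eps(s+s')^{\beta-2}.\label{G2}
\end{gather}
\end{proposition}

\pf Let $\mathcal S$ be the set of positive symmetric series $\Sigma$, with terms of even total degree, such that on $[0,\gamma)^2$
\[
\Sigma\le\tfrac12,\qquad\partial_x\Sigma\le1,\qquad\partial_x^2\Sigma\le s^{\beta-1}.
\]
It is complete for the supremum norm on the closed bidisc of radius $\gamma$. For $\Sigma\in\mathcal S$, put $h=(1-\Sigma(\gamma,\gamma))/\gamma^2$ and $G=(1-hxx'-\Sigma)^{-1}$. On $[0,\gamma)^2$ we have
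\[
1/G=h(\gamma^2-xx')+\Sigma(\gamma,\gamma)-\Sigma(x,x')\ge(s+s')/4 .
\]
This gives \eqref{G1}, and also $\partial_x^2G\le CG^3+s^{\beta-1}G^2$. Let $\widehat\Sigma=B+\Xi$ be computed from this $G$. We use two systems of charges.

(A) Take $d_a=d_{a'}=2+\beta$ and a charge $1$ on any one edge. A set missing one of $a,a'$ has charge at most $3+\beta$. The pair $\{a,a'\}$ has charge $4+2\beta$, and the total is $5+2\beta$. So Lemma~\ref{power} applies, and $\widehat\Sigma$, $\partial_x\widehat\Sigma$ are $O(\eps)$. Moreover, two elements of $\mathcal S$ satisfy $|G_1-G_2|\le2|G_1G_2|\,\|\Sigma_1-\Sigma_2\|_\infty$. Hence $\Sigma\mapsto\widehat\Sigma$ is $C\eps$-Lipschitz.

(B) Take $d_a=1+2\beta$, $d_{a'}=2+\beta$, a charge $1$ on an edge at $a$, and another charge $1$ on an edge at $a$ or $a'$. A set missing one of $a,a'$ has charge at most $3+2\beta$. The pair $\{a,a'\}$ has charge $3+3\beta$, and the total is $5+3\beta$. So the lemma applies and leaves a factor $s^{\beta-1}$. The term $s^{\beta-1}G^2$ in $\partial_x^2G$ is covered by (A). Using symmetry for the mixed derivative, we obtain
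\begin{equation}\label{S2b}
\partial_x^2\widehat\Sigma\le C\eps\,s^{\beta-1},\qquad\partial_x\partial_{x'}\widehat\Sigma\le C\eps\,(s+s')^{\beta-1}.
\end{equation}

Thus $\Sigma\mapsto\widehat\Sigma$ is a contraction of $\mathcal S$. Let $\Sigma$ be its fixed point, with the corresponding $h$. At this $h$, the combinatorial series $\Sigma_{\rm comb}$ is the increasing limit of the iteration of \eqref{Xi} from $0$. So $\Sigma_{\rm comb}\le\Sigma$ coefficientwise. By (A), $\|\Sigma-\Sigma_{\rm comb}\|_\infty\le C\eps\|\Sigma-\Sigma_{\rm comb}\|_\infty$, and the two series coincide.

It remains to prove \eqref{G2}. Set $Z=h\gamma^2+\gamma\partial_x\Sigma(\gamma,\gamma)=1+O(\eps)$ and $\mathcal E=1/G-Z/G_*$. By \eqref{S2b}, $\mathcal E$ has norm $O(\eps)$ in $C^{1,\beta}([-\gamma,\gamma]^2)$. By symmetry and parity, it vanishes with its gradient at the two corners $\pm(\gamma,\gamma)$. The distance to these corners is at most $C/G_*$. Therefore
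\[
|\mathcal E|\le C\eps\,G_*^{-1-\beta},\qquad|\nabla\mathcal E|\le C\eps\,G_*^{-\beta},\qquad|\partial_x\partial_{x'}\mathcal E|\le C\eps(s+s')^{\beta-1}.
\]
Now differentiate $\ln(G_*/G)=\ln(Z+G_*\mathcal E)$ and use $G_*\le2/(s+s')$. \epf

From now on $h$ is the value constructed in this proof.

\subsection{Comparison with rigid loops}

The potential of non-crossing rigid loops with $h=\gamma^{-2}$ is $U_*(x)=n\rho(\ln G_*(x,\cdot))$. Set $\mathcal N=U_0+U-U_*$.

\begin{proposition}\label{PN}
We have $|\mathcal N(x)|\le C\eps$ for complex $|x|\le3\gamma/4$, and $|\mathcal N'''(x)|\le C\eps\,s^{\alpha-1}$ on $(-\gamma,\gamma)$.
\end{proposition}

\pf For $|x|\le3\gamma/4$ we have $\ln G-\ln G_*=O(\eps)$ and $\Xi G=O(\eps)$. The sum in \eqref{U} is $O(\eps)$, by the charge $d_a=2+\beta$. This proves the first claim.

Next, $U_*'''=2n\rho((\partial_x\ln G_*)^3)$. By \eqref{G2} and $\alpha\le2\beta$,
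\[
\big|(\partial_x\ln G)^3-(\partial_x\ln G_*)^3\big|\le C\eps(s+s')^{\beta-3}\le C\eps\,s^{\alpha-1}\,s'^{\,-2-\beta},
\]
which we integrate using \eqref{H}. The terms of \eqref{d1} containing $B$ are $O(\eps)$.

For $Y_1$, take $d_a=1+\beta+\alpha$ and a charge $1$ on at most three distinct edges at $a$. Since $S$ is simple, a pair has charge at most $2+\beta+\alpha$. The total is at most $4+\beta+\alpha\le4+3\beta$. Hence $|Y_1|\le C\eps s^{\alpha-1}$. \epf

For comparison, $U_*'''$ is of order $s^{b-1}$ when $\rho$ has density of order $s^{1+b}$. Since $\alpha>b$, the term $\mathcal N$ is less singular.

\subsection{First variation}

Let $R=\gamma^2/4$. We use the variables
\[
t=r/R,\qquad y=1-t,
\]
and regard functions on $[0,R)$ as functions of $r$, $t$ or $y$ as convenient. At $x=2\sqrt r\cos\phi$ we have $s=y+t\sin^2\phi\ge y$. As $\alpha<1/2$, it follows that
\begin{equation}\label{abel}
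E_r[s^{\alpha-1}]\le C\,y^{\alpha-1/2}.
\end{equation}
Let $\mathcal T$ be the operator defined by \eqref{nu} on $[0,R)$ for our $\rho$. Let $T$ be the operator obtained by keeping only $n\nu_\psi(\ln G_*(x,\cdot))$ in $\mathrm DQ[\nu_\psi]$. With $c_k=4^{-k}\binom{2k}{k}$,
\begin{equation}\label{T}
T\psi(t)=\frac n2\sum_{k\ge1}kc_k^2\,t^k\int_0^1t'^{\,k-1}\psi(t')\,\dd t'.
\end{equation}
Set $\|\psi\|=\sup y^{1/2-\beta'}|\psi|$.

\begin{proposition}\label{PT}
Let $\psi\ge0$ with $\|\psi\|<\infty$, and let $\nu=\nu_\psi$. Then
\begin{equation}\label{Sdot}
|\dot\Sigma|\le C\eps\|\psi\|\min(s,s')^{\beta-1},\qquad|\mathcal T\psi-T\psi|\le C\eps\|\psi\|\,y^{\alpha-1/2}.
\end{equation}
\end{proposition}

\pf We can write $\nu(f)=\psi(0)f(0)+\int f'(x)\,\mathrm{sgn}(x)\chi(x)\,\dd x$, where
\[
\chi(x)=\frac{|x|}{2\pi}\int_{x^2/4}^R\frac{\psi(r)\,\dd r}{r\sqrt{4r-x^2}}\le C\|\psi\|\,s^{\beta'} .
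\]
The bound follows from $4r-x^2=\gamma^2(s-y)$ near $\pm\gamma$, and from $\frac{|x|}{2\pi}\int_{x^2/4}^\infty\frac{\dd r}{r\sqrt{4r-x^2}}=\frac12$ near $0$. So $\int\chi s^{-1-\beta}\dd x\le C\|\psi\|$. Replacing $\rho$ by $\nu$ at a vertex $i$ thus costs a charge $1$ on $i$, and a charge $1$ on the edge at $i$ which is differentiated, if there is one. The term $\psi(0)f(0)$ costs nothing, since $f(0)\le\rho(f)$ for positive $f$.

\emph{Bound on $\dot\Sigma$.} By \eqref{Xi}, $\dot\Sigma$ is the sum of the terms with one replacement $\rho\to\nu$ or $G\to G^2\dot\Sigma$. It is the increasing limit of the iteration of this linear equation from $0$. Suppose that one iterate is at most $K\min(s,s')^{\beta-1}$.

Consider a replacement $\rho\to\nu$ at $i$, with differentiated edge $e$. Exchanging $a$ and $a'$ if necessary, we may assume $e\ne ia'$. Take $d_a=1+2\beta$, $d_{a'}=2+\beta$ and $d_i=d_e=1$. Pairs other than $\{a,a'\}$ have charge at most $3+2\beta$. Sets missing one of $a,a'$ have charge at most $4+\beta$. The pair $\{a,a'\}$ has charge $3+3\beta$, and the total is $5+3\beta$. So the lemma applies and leaves $s^{\beta-1}$.

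A replacement $G\to G^2\dot\Sigma$ costs a charge $1$ on an edge and a factor $Ks_i^{\beta-1}$ at one endpoint $i$. If $i\notin\{a,a'\}$, the charges just used apply. If $i\in\{a,a'\}$, we use (A). Hence the next iterate is at most $C\eps(\|\psi\|+K)\min(s,s')^{\beta-1}$, which proves the first bound.

\emph{Bound on $Y_2'$.} Take $d_a=1+\beta+\alpha$ and a charge $1$ on the edge at $a$ hit by $\partial_x$. The replacement adds a charge $1$ on an edge not containing $a$, and a charge on an endpoint $i$ of that edge. The latter is $1$ for $\rho\to\nu$, in which case $i$ is not adjacent to $a$. It is $1-\beta$ for $G\to\dot G$. In both cases pairs have charge at most $3+\alpha\le3+2\beta$, and the total is at most $4+\beta+\alpha$. So $|Y_2'|\le C\eps\|\psi\|s^{\alpha-1}$.

\emph{Conclusion.} The terms $\dot U_0'$ and $\psi(0)\partial_x\ln G(x,0)$ are $O(\eps\|\psi\|)$. By \eqref{G2},
\begin{equation}\label{mainterm}
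\int\chi(x')\,\big|\partial_x\partial_{x'}\ln(G/G_*)\big|\,\dd x'\le C\eps\,s^{\alpha-1}\int\chi(x')\,s'^{\,-1-\beta}\,\dd x'\le C\eps\|\psi\|s^{\alpha-1}.
\end{equation}
Insert these bounds in \eqref{d2} and use \eqref{abel}. \epf

\section{The master operator}\label{S5}

Besides $T$, we need the operator
\[
\widetilde T\sigma(t)=\frac n2\sum_{k\ge2}kc_k^2\,\frac{k-1}{k+1}\,t^{k-2}\int_0^1t'^{\,k+1}\sigma(t')\,\dd t'.
\]
Wallis' inequalities give $\frac1\pi-\frac Ck\le kc_k^2\le\frac1\pi$. Also $\max(t,t')(y+y')\le1-tt'\le y+y'$. So the kernels of $T$ and $\widetilde T$ are non-negative and satisfy
\begin{equation}\label{ker}
0\le\frac{n}{2\pi(y+y')}-\text{kernel}\le C\big(1+|\ln(y+y')|\big).
\end{equation}

For $m\ge0$ let $H_m\varphi(y)=\frac1\pi\int_m^\infty\frac{\varphi(y')\,\dd y'}{y+y'}$. We recall that $H_0\,y^{z-1/2}=y^{z-1/2}/\cos\pi z$ for $|z|<1/2$. Define
\[
\omega_0(y)=y^{b-1/2},\qquad\omega_m(y)=a_b\,m^{b-1/2}\,\mathsf P_{b-1/2}(y/m),\qquad a_b=\frac{\sqrt\pi\,\Gamma(b+1/2)}{2^{b-1/2}\,\Gamma(b)},
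\]
where $\mathsf P$ is the Legendre function. We use the following classical facts. Mehler's integral states that $\frac n2H_m\omega_m=\omega_m$ on $[m,\infty)$. The function $\omega_1$ is positive, with $\omega_1(1)=a_b$ and $\omega_1(y)=y^{b-1/2}+O(y^{-b-1/2})$. Hence $\omega_m\asymp y^{b-1/2}$ uniformly for $y\ge m$. Finally, the Laplace transform of $\mathsf P$ is a Bessel function:
\begin{equation}\label{bessel}
\frac1{\Gamma(b+\frac12)}\int_\zeta^\infty e^{-y}\omega_\zeta(y)\,\dd y=\frac{2(\zeta/2)^bK_b(\zeta)}{\Gamma(b)}=\frac1{\Gamma(b)}\int_0^\infty\tau^{b-1}e^{-\tau-\zeta^2/4\tau}\,\dd\tau=:\mathcal K(\zeta).
\end{equation}

\begin{lemma}\label{lin}
Let $0\le m<1$, and let $L$ be $T$ or $\widetilde T$ restricted to $y\in(m,1)$. Then $1-L$ has a positive inverse on the space of functions with $y^{1/2}\varphi$ bounded. With constants independent of $m$:
\begin{itemize}
\item[(a)] if $|f|\le y^{\alpha-1/2}$, then $(1-L)^{-1}f=c\,\omega_m+O(y^{\alpha-1/2})$ for some $|c|\le C$, and in particular it is $O(y^{b-1/2})$;
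\item[(b)] $(1-L)^{-1}1\ge C^{-1}y^{b-1/2}$.
\end{itemize}
\end{lemma}

\pf On this space $H_m$ has norm at most $1$, so $L$ has norm at most $n/2<1$. The inverse is the Neumann series.

(b) By \eqref{ker} and Mehler's integral, $\omega_m-L\omega_m\le C$ on $(m,1)$. Apply $(1-L)^{-1}$.

(a) Let $\Omega=Ky^{b-1/2}-y^{\alpha-1/2}$. For $K$ large, $\Omega\ge0$ on $(0,1)$, and
\[
\Omega-L\Omega\ge\Big(\frac{\cos\pi b}{\cos\pi\alpha}-1\Big)y^{\alpha-1/2}+\frac n{2\pi}\int_1^\infty\frac{\Omega(y')\,\dd y'}{y+y'}\ge C^{-1}y^{\alpha-1/2}.
\]
So $\varphi=(1-L)^{-1}f$ is $O(y^{b-1/2})$. Extend $\varphi$ by $0$ for $y>1$. Let $\tilde f=\varphi-\frac n2H_m\varphi$ on $(m,\infty)$, and $\tilde f=0$ on $(0,m)$. By \eqref{ker}, $|y^{1/2}\tilde f|\le C\min(y^\alpha,1)$.

After conjugation by $y^{1/2}$, the operator $H_0$ is a convolution in $\ln y$ with symbol $1/\cosh\pi p$. So $(1-\frac n2H_0)^{-1}-1$ becomes the convolution with
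\[
\frac{\cot\pi b}{\pi}\,\frac{\sinh(1-b)\zeta}{\sinh\zeta}=\frac{\cot\pi b}\pi\,e^{-b|\zeta|}\big(1+O(e^{-|\zeta|})\big).
\]
Since $b<\alpha<1$, the function $\Psi=(1-\frac n2H_0)^{-1}\tilde f$ satisfies on $(0,1)$
\[
\Psi=c\,\omega_0+O(y^{\alpha-1/2}),\qquad c=\frac{\cot\pi b}{\pi}\int_0^\infty\tilde f(y)\,y^{-b-1/2}\,\dd y .
\]
If $m=0$ we are done. Otherwise $\varphi=\Psi-\mathsf B\Psi$ on $(m,\infty)$, where
\[
\mathsf B\Psi=(1-\tfrac n2H_m)^{-1}\,\tfrac n2H_0(\Psi\mathbf 1_{(0,m)}).
\]
The operator $\mathsf B$ is positive. Also $\mathsf B\omega_0=\omega_0-\omega_m$, since both sides are $O(y^{-1/2})$ and have the same image under $1-\frac n2H_m$. The error term of $\Psi$ is at most $Cm^{\alpha-b}\omega_0$ on $(0,m)$. Its image under $\mathsf B$ is thus at most $Cm^{\alpha-b}\omega_0\le Cy^{\alpha-1/2}$ on $(m,1)$. \epf

The same proof applies to $zL$, with $b(z)$ in place of $b$. The constants are uniform for $z$ in a neighborhood of $1$ where $\beta'<b(z)<\alpha$.

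\section{The critical point}\label{S6}

\subsection{A solution of the substitution equation}

We take $u=1$ and look for $v'(Rt)=p(t):=\int_t^1\sigma$, with unknown $\sigma$. Given $\sigma$, set
\begin{equation}\label{rhosig}
R=\Big(\int_0^1p\Big)^{-1},\qquad\gamma=2\sqrt R,\qquad\rho(f)=R\int_0^1E_{Rt}[f]\,p(t)\,\dd t .
\end{equation}
Then $\rho$ is a probability measure, with moments $\rho(x^{2k})=\frac{Rc_k\gamma^{2k}}{k+1}\int_0^1t^{k+1}\sigma$. Insert $Q=gx^4/4+U_*+\mathcal N$ in \eqref{v}. Comparing derivatives and values at $t=0$, we see that $v'(Rt)=p(t)$ is equivalent to
\begin{equation}\label{fp}
\boxed{\;\sigma=\lambda+\widetilde T\sigma+\mathsf e,\qquad\Lambda(\sigma):=\int_0^1\Big(1+\frac{nt^2}{16}\Big)\sigma\,\dd t=1-\mathcal N''(0),\;}
\end{equation}
where $\lambda=6gR$ and $\mathsf e(t)=\frac R{8r^2}E_r[\theta^2(\theta-2)\mathcal N]$.

For $\mathcal N=0$, the solution is $\sigma_0=\lambda_0(1-\widetilde T)^{-1}1$, with $\lambda_0>0$ fixed by $\Lambda(\sigma_0)=1$. It satisfies $4hR=1$ and $v'(R)=0$, which are the equations of the dilute point $(g^*,h^*)$ of \cite{BBG} (see also \cite[\S2.1]{DG}). By Lemma~\ref{lin}, $\sigma_0\asymp y^{b-1/2}$. Fix $K$ such that $2/K\le\sigma_0\le\frac K2y^{b-1/2}$, and let
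\[
\mathcal U=\{\sigma:\ K^{-1}\le\sigma\le Ky^{b-1/2}\}.
\]
This set is convex, and it is compact and metrizable for the weak topology of $L^2(0,1)$.

\begin{proposition}\label{Pfix}
Equation \eqref{fp} has a solution $\sigma\in\mathcal U$ with $\lambda=\lambda_0+O(\eps)$ and $\sigma=\sigma_0+O(\eps y^{b-1/2})$. Moreover $\sigma\sim c\,y^{b-1/2}$ as $y\to0$, with $c>0$.
\end{proposition}

\pf Let $\sigma\in\mathcal U$. Then $p\le Cy^{b+1/2}$, so $\rho$ has density at most $C\int_0^sy^{b+1/2}(s-y)^{-1/2}\dd y=Cs^{1+b}$. Thus \eqref{H} holds with $M$ depending only on $n$, and Section~\ref{S4} provides $h$ and $\mathcal N$.

We claim that $\mathcal N''(0)=O(\eps)$ and $|\mathsf e|\le C\eps y^{\alpha-1/2}$. The first bound follows from Proposition~\ref{PN} and Cauchy's estimates. So does the second for $t\le1/4$, because $\mathcal N$ is even and $\theta^2(\theta-2)$ kills $1$ and $x^2$. For $t\ge1/4$, use the bound on $\mathcal N'''$ and \eqref{abel}.

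Let $\widehat\sigma=(1-\widetilde T)^{-1}(\lambda+\mathsf e)$, with $\lambda$ chosen so that $\Lambda(\widehat\sigma)=1-\mathcal N''(0)$. By Lemma~\ref{lin}, $\lambda=\lambda_0+O(\eps)$ and $\widehat\sigma=\sigma_0(1+O(\eps))$. So $\widehat\sigma\in\mathcal U$.

We check that $\sigma\mapsto\widehat\sigma$ is continuous. Let $\sigma_j\to\sigma$ weakly, and rescale $x$ by $\gamma_j$. Then $\gamma_j\to\gamma$, and the densities of $\rho_j$ converge pointwise under the bound $Cs^{1+b}$. The $\Sigma_j$ are equicontinuous on the closed unit bidisc. By dominated convergence in \eqref{Xi}, any limit point is a fixed point of the contraction associated with $\rho$. Hence $\Sigma_j\to\Sigma$. By \eqref{U}, $\mathcal N_j\to\mathcal N$ locally uniformly. So $\mathsf e_j\to\mathsf e$ pointwise under the bound $Cy^{\alpha-1/2}$, and $\widehat\sigma_j\to\widehat\sigma$ in $L^2$ by dominated convergence.

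Schauder's theorem gives a fixed point. Its asymptotics follow from Lemma~\ref{lin}(a), and $c>0$ because $\sigma\ge\sigma_0/2$. \epf

We now fix this solution, and with it $R$, $\gamma$, $h$ and $g=\lambda/6R>0$. Then $(g,h)=(g^*,h^*)+O(\eps)$. The function $v$ is increasing on $[0,R]$, and $v(R)=R\int_0^1p=1$. So $\rho$ solves \eqref{v}--\eqref{sub} at $u=1$.

\subsection{Identification with the generating series}

\begin{proposition}\label{Pid}
We have $W_k(1)=\rho(x^{2k})$ for all $k$.
\end{proposition}

\pf Use a bar for the quantities attached to the combinatorial solution at $u=1$. It is the smallest solution, so $\bar q_k\le q_k$. Thus $\bar v\ge v$ and $\bar v'\ge v'\ge0$ on $[0,R]$, and $\bar R\le R$.

Let $\Delta=J_1-\bar J_1$, so that $\rho-\bar\rho=\nu_\Delta$ and $0\le\Delta\le1$. We have $\Delta\le\bar v-v$ on $[0,R)$. Indeed, this is an equality for $r<\bar R$, and $\bar v(r)\ge1$ for $r\ge\bar R$.

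Each $q_k$ is a positive series in the moments. It is therefore convex along the segment from $\bar\rho$ to $\rho$, which gives $q_k-\bar q_k\le\mathrm Dq_k[\nu_\Delta]$, the differential being taken at $\rho$. By Proposition~\ref{PT},
\[
\Delta\le\mathcal T\Delta\le T\Delta+C\eps\|\Delta\|\,y^{\alpha-1/2}.
\]
Lemma~\ref{lin} yields $\|\Delta\|\le C\eps\|\Delta\|$. Hence $\Delta=0$. \epf

\section{Critical exponents}\label{S7}

We keep the notations $R,\gamma,s,y,G,\mathcal T$ for the critical solution. An index $u$ refers to the model with the same $(g,h)$ and vertex weight $u<1$. Its positive series increase to the critical ones as $u\uparrow1$.

\subsection{Perimeter, gasket and nesting}

By Propositions~\ref{Pfix} and~\ref{Pid},
\[
W_k(1)=\frac{Rc_k\gamma^{2k}}{k+1}\int_0^1t^{k+1}\sigma\,\dd t\sim C_1\gamma^{2k}k^{-2-b}.
\]
This is (i). Integrating $\sigma$ twice gives, with $c>0$,
\begin{equation}\label{J}
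J_1=1+\sum_{k\ge1}q_k\binom{2k-1}{k}(Rt)^k-Rt\ \sim\ c\,(1-t)^{3/2+b}\qquad(t\uparrow1).
\end{equation}
Curien, Miermont and Riera \cite[Theorem 1.1]{CMR} prove the following. Suppose that the middle expression in \eqref{J} is equivalent to a positive multiple of $(1-t)^a$ with $3/2\le a<2$, where $R$ is the smallest root of $v=1$. Then the $(q_k)$-Boltzmann map with $L$ vertices, with distances divided by $L^{1/2a}$, converges to a multiple of the stable carpet of index $a$. The gasket of a disc of perimeter $2$, with its boundary closed into a root edge, is such a Boltzmann map. This proves (iv).

By \eqref{psi}, pointed discs with weight $z^D$ are counted by
\begin{equation}\label{pointed}
\nu_{\psi^{(z)}}(x^{2k})=kc_k\gamma^{2k}\int_0^1t^{k-1}\psi^{(z)}\,\dd t,\qquad\psi^{(z)}=\sum_{j\ge0}z^j\mathcal T^j1 .
\end{equation}
By Proposition~\ref{PT}, any partial sum $\varphi$ of this series has finite norm, and
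\[
\varphi\le1+z\mathcal T\varphi\le zT\varphi+(1+C\eps\|\varphi\|)\,y^{\alpha-1/2}.
\]
For $z$ near $1$, Lemma~\ref{lin} gives $\varphi\le C(1+C\eps\|\varphi\|)y^{b(z)-1/2}$, and hence $\|\varphi\|\le C$. So the series converges, and
\[
\psi^{(z)}=(1-zT)^{-1}\big(1+O(\eps y^{\alpha-1/2})\big)\asymp y^{b(z)-1/2}.
\]
Thus \eqref{pointed} is of order $\gamma^{2k}k^{-b(z)}$, which is the first claim of (v). The second follows from Markov's inequality, since $b'(1)=-n/(\pi\sqrt{4-n^2})$. At $z=1$, Lemma~\ref{lin}(a) gives more precisely
\begin{equation}\label{psi1}
\psi_1=c_*y^{b-1/2}+O(y^{\alpha-1/2}),\qquad c_*>0 .
\end{equation}

\subsection{Approach to criticality}

Let $m=m(u)=1-R_u/R$. It decreases to $0$ as $u\uparrow1$. The function $\psi_u$ lives on $y>m$, and $\psi_u\le\psi_1$. We will use the following consequence of convexity. If $f$ is a positive series, $x\ge0$, and $\tilde x>x$ is defined by $s(\tilde x)=s(x)/2$, then
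\begin{equation}\label{cauchy}
f'(x)\le Cs^{-1}f(\tilde x).
\end{equation}

\begin{proposition}\label{Pnear}
We have $m\asymp\sqrt{1-u}$. Moreover $\psi_u=c(u)\,\omega_m+O(y^{\alpha-1/2})$ uniformly on $(m,1)$, with $c(u)\to c_*$ as $u\uparrow1$.
\end{proposition}

\pf The series $\ln G_u$ is positive in $x,x',u$. So $0\le\ln G-\ln G_u\le(1-u)G\dot\Sigma$ coefficientwise, where $\dot\Sigma$ is the variation in the direction $\nu_{\psi_1}$. Let $\mu\ge m$. By \eqref{Sdot} and \eqref{cauchy}, for $s,s'\ge\mu$,
\[
\big|\partial_x\partial_{x'}\ln(G/G_u)\big|\le C\eps(1-u)\frac{\min(s,s')^{\beta-1}}{ss'(s+s')}\le C\eps\,\frac{1-u}{\mu^2}\,(s+s')^{\beta-2}.
\]
So \eqref{mainterm} extends to $G_u$ in this range. The other terms in the proof of Proposition~\ref{PT} are positive series, bounded by their values at $u=1$. Hence, for $\psi\ge0$ supported in $y>\mu$,
\begin{equation}\label{Tu}
|\mathcal T_u\psi-T\psi|\le C\eps\Big(1+\frac{1-u}{\mu^2}\Big)\|\psi\|\,y^{\alpha-1/2}\qquad\text{on }(\mu,1).
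\end{equation}

Since $J_u(R_u)=0$, equations \eqref{psi} and \eqref{J} give
\begin{equation}\label{volt}
\int_u^1\psi_{u'}(R_u)\,\dd u'=J_1(R_u)\asymp m^{b+3/2}.
\end{equation}
The integrand is at most $Cm^{b-1/2}$, so $m^2\le C(1-u)$.

For the converse, take $\mu=\max(m,\sqrt{1-u})$. On $(\mu,1)$ we have $\psi_u\ge1+\mathcal T_u(\psi_u\mathbf 1_{y>\mu})$. By \eqref{Tu} and Lemma~\ref{lin}, $\psi_u\ge C^{-1}y^{b-1/2}$ there. By monotonicity, the integrand in \eqref{volt} is at least $C^{-1}\mu^{b-1/2}$. So $(1-u)\mu^{b-1/2}\le Cm^{b+3/2}$. Whichever term realizes the maximum $\mu$, this gives $1-u\le Cm^2$.

We can now apply \eqref{Tu} with $\mu=m$. Lemma~\ref{lin}(a) gives the expansion of $\psi_u$. For fixed $y$, we have $\psi_u(y)\to\psi_1(y)$ and $\omega_m(y)\to y^{b-1/2}$. Comparing with \eqref{psi1}, $\limsup|c(u)-c_*|\le Cy^{\alpha-b}$. Finally let $y\to0$. \epf

\subsection{Volume}

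By \eqref{psi}, $W_k'(u)=kc_k\gamma^{2k}\int_m^1(1-y)^{k-1}\psi_u\,\dd y$. In particular $W_k'(1)\sim c\,\gamma^{2k}k^{-b}$ with $c>0$. Together with (i), this gives $\mathbb E_k[V]=W_k'(1)/W_k(1)\sim C_3k^2$. Proposition~\ref{Pnear} and \eqref{bessel} give
\begin{equation}\label{ratio}
\frac{W_k'(u)}{W_k'(1)}\le Ce^{-km/4},\qquad\frac{W_k'(u)}{W_k'(1)}\to\mathcal K(\zeta)\quad\text{when }k\to\infty,\ km\to\zeta .
\end{equation}

\begin{lemma}\label{Lm}
We have $m(u)\sim c_0\sqrt{1-u}$ as $u\uparrow1$, where $c_0^2=4bC_3$.
\end{lemma}

\pf The functions $\lambda\mapsto j\,m(1-\lambda/j^2)$ are increasing and of order $\sqrt\lambda$, uniformly in $j$. Let $\mathsf m(\lambda)$ be a pointwise limit along a subsequence. Fix $\kappa>0$ and take $k=\lfloor\kappa j\rfloor$ in $W_k(1)=\int_0^1W_k'(u)\,\dd u$. By \eqref{ratio} and dominated convergence,
\[
\frac1{C_3\kappa^2}=\int_0^\infty\mathcal K(\kappa\,\mathsf m(\lambda))\,\dd\lambda=\frac{\kappa^{2b}}{\Gamma(b)}\int_0^\infty\tau^{b-1}e^{-\kappa^2\tau}\Big(\int_0^\infty e^{-\mathsf m(\lambda)^2/4\tau}\,\dd\lambda\Big)\dd\tau .
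\]
By uniqueness of the Laplace transform, used twice, this determines the image of Lebesgue measure under $\mathsf m$. It therefore determines the increasing function $\mathsf m$ almost everywhere. The function $c_0\sqrt\lambda$ satisfies the equation, so it is the only possible limit. The claim follows by monotonicity. \epf

Integrating \eqref{ratio} once more, we obtain for $\lambda\ge0$
\[
\mathbb E_k\big[(1-\lambda/k^2)^V\big]=\frac{W_k(1-\lambda/k^2)}{W_k(1)}\longrightarrow C_3\int_\lambda^\infty\mathcal K(c_0\sqrt{\lambda'})\,\dd\lambda'=\frac1{\Gamma(1+b)}\int_0^\infty\tau^be^{-\tau}e^{-\lambda bC_3/\tau}\,\dd\tau .
\]
So $V/k^2$ converges in law to $bC_3/\xi$. This proves (iii).

\subsection{Generating series of spheres}

Let $u<1$. In this paragraph $\rho$ and $Q$ are taken at $u$, dots are $u$-derivatives, and $\nu=\dot\rho=\nu_{\psi_u}$. We write $\psi_u(R_u)$ for the limit from the left. The next formula is an analogue, for three marked vertices, of the expression of $\omega_3^0$ in \cite{B14}.

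\begin{lemma}\label{LF}
We have
\[
F'''(u)=\frac{\dot R_u}{R_u}\,\psi_u(R_u)^2-\frac1u+\mathrm D^3\mathcal C[\nu,\nu,\nu],\qquad 0\le\mathrm D^3\mathcal C[\nu,\nu,\nu]\le Cm^{3\beta-2}.
\]
\end{lemma}

\pf A marked vertex either belongs to a non-trivial component of unvisited edges, or is a hole of length $0$. So $F'=\partial_uF_{\rm us}+Q(0)$. Here $F_{\rm us}(u,q)$ counts usual bipartite maps on the sphere, and $\partial_u$ is taken at fixed $q$. We have $\partial_{q_k}\partial_uF_{\rm us}=\binom{2k}kR_u^k/2k$, and consequently $\partial_u^2F_{\rm us}=\ln(R_u/u)$. Therefore $F''=\ln(R_u/u)+E_{R_u}[\dot Q]$. Since $\psi_u=1+r\partial_rE_r[\dot Q]$, another derivative gives
\[
F'''=\frac{\dot R_u}{R_u}\psi_u(R_u)-\frac1u+E_{R_u}[\ddot Q].
\]
On the other hand, \eqref{nu} gives
\[
\nu(\ddot Q)=E_{R_u}[\ddot Q]+\mathcal I,\qquad\dot\nu(\dot Q)=\frac{\dot R_u}{R_u}\psi_u(R_u)\big(\psi_u(R_u)-1\big)+\mathcal I,\qquad\mathcal I=\int_0^{R_u}(\psi_u-1)\,\dot\psi_u\,\frac{\dd r}{r}.
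\]
The symmetry of $\mathrm D^2\mathcal C$ implies $\nu(\ddot Q)-\dot\nu(\dot Q)=\mathrm D^3\mathcal C[\nu,\nu,\nu]$. The formula follows.

The third differential is a positive series, and the contribution of $\mathcal C_0$ is bounded. In \eqref{d3} we drop the negative term, and bound $G_u$ and $\dot\Sigma_u$ by their critical values. The measures $\rho$ and $\chi$ are supported in $s\ge m$. They still satisfy \eqref{H} and $\chi\le Cs^{\beta'}$, because $s^{-2-\beta}$ is a positive series in $x$ and $\psi_u\le\psi_1$. By \eqref{G1} and \eqref{Sdot},
\[
|G\dot\Sigma|^3\le C(ss')^{-2-\beta}\min(s,s')^{5\beta-2},
\]
so the first term of \eqref{d3} is $O(m^{3\beta-2})$.

In $Y_3$, we use \eqref{cauchy} at each vertex carrying $\nu$. This costs a charge $2$ on that vertex, and a factor $C$ per edge for halving $s$. An edge carrying $\dot G$ costs a charge $1$ on itself and $1-\beta$ on one endpoint. A single vertex then has charge at most $2+2(1-\beta)$. A pair has charge at most $4+(1-\beta)$, thanks to the exclusion in Lemma~\ref{der}. The total is at most $6$. So Lemma~\ref{power} applies with $\eta=2-3\beta$. As all $s_i\ge m/2$, we get $Y_3\le Cm^{3\beta-2}$. \epf

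By Proposition~\ref{Pnear}, $\psi_u(R_u)\sim c_*a_b\,m^{b-1/2}$. Integrate the formula of Lemma~\ref{LF} from $u$ to $1$. Using Lemma~\ref{Lm} and $3\beta/2>b$, we find
\[
\boxed{\;F''(1)-F''(u)\sim\frac{(c_*a_b)^2}{2b}\,c_0^{2b}\,(1-u)^b .\;}
\]
In particular $F(1)$ is finite. The quotient $(F''(1)-F''(u))/(1-u)$ is the generating series of the monotone sequence $\big(\sum_{V>L+2}V(V-1)F_V\big)_{L\ge0}$. Karamata's theorem gives (ii), and completes the proof of Theorem~\ref{main}. \hfill$\Box$

\subsection{Scope of the method}

The proof uses that the perturbation is small and non-negative. It constructs a dilute point near $(g^*,h^*)$, but does not determine the whole phase diagram, and it treats only planar topologies. In the dense phase the density is of order $s^{1-b}$, and the integral in \eqref{H} diverges. This agrees with the prediction of \cite{JRS} that crossings drive the dense phase to a different universality class. That prediction remains open.

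\end{document}
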